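# The Goldberg conjecture for four-manifolds with $c_1^2\ge c_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed almost Kähler Einstein four-manifold with $\chi+3\tau\ge0$ is Kähler. In particular, the Goldberg conjecture holds for all four-manifolds of non-negative signature. We also prove it for all four-manifolds of non-positive sectional curvature. As a further application, a compact Kähler surface with two distinct constant Ricci eigenvalues is locally a product. This settles the case left open by Apostolov, Drăghici and Moroianu.

## 1. Introduction

An almost Hermitian manifold $(M,g,J)$ is *almost Kähler* if $\omega=g(J\cdot,\cdot)$ is closed. The Goldberg conjecture [G], from 1969, states that a compact almost Kähler Einstein manifold is Kähler.

### Previous results

Sekigawa [S] proved the conjecture when the scalar curvature $s$ is non-negative. Compactness is essential: there are local counterexamples in dimension four [NP] and complete ones in every higher even dimension [ADM].

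For $s<0$ the conjecture is open, even in dimension four. See [AD] for a survey and [F] for a recent account. In dimension four it has been proved under additional pointwise equations on the curvature, for example:

* the $*$-scalar curvature is constant, or $W^+=0$ (Armstrong [Ar1]);
* the metric is $*$-Einstein or weakly $*$-Einstein (Oguro–Sekigawa [OS], Oguro–Sekigawa–Yamada [OSY], Armstrong [Ar2]);
* the Weyl tensor is Hermitian (Apostolov–Armstrong [AA]).

There are also restrictions on possible four-dimensional counterexamples. Armstrong [Ar1] showed that the Nijenhuis tensor must vanish somewhere. LeBrun proved that $\int|W^+|^2\le\int s^2/24$ [L2], and that negative $*$-scalar curvature implies symplectic minimality [L1].

Apostolov, Drăghici and Moroianu [ADM] linked the conjecture to compact Kähler surfaces with two distinct constant Ricci eigenvalues. They proved that such a surface is locally a product, except possibly when both eigenvalues are negative. An exception would give a counterexample to the conjecture. This case has remained open; see [DP].

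### New results

All manifolds are connected. An almost Kähler four-manifold is oriented by $\omega\wedge\omega$. We write $\chi$ for its Euler characteristic and $\tau$ for its signature, so that $c_1^2-c_2=\chi+3\tau$.

**Theorem A.** *A closed almost Kähler Einstein four-manifold with $\chi+3\tau\ge0$ is Kähler.*

The extra hypothesis is purely topological. Closed Einstein four-manifolds have $\chi\ge0$, so it holds whenever $\tau\ge0$. Thus, on any closed orientable Einstein four-manifold, the conjecture holds for at least one of the two orientations. It holds for both if $|\tau|\le\chi/3$.

Theorem A rests on a new integral inequality. Let $U$ be the open set where $\nabla\omega\neq0$. On $U$, the image of the Nijenhuis tensor is a field $\mathcal N$ of $J$-invariant $2$-planes. Let $K$ denote sectional curvature.

**Theorem B.** *On a closed almost Kähler four-manifold with $J$-invariant Ricci tensor,*
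$$\int_U\big(2K(\mathcal N)-K(\mathcal N^\perp)\big)\ \ge\ \frac12\int_M|\nabla\omega|^2 .$$
*If the metric is Einstein, the left side equals $\int_UK(\mathcal N)$. Hence a closed almost Kähler Einstein four-manifold is Kähler if its sectional curvature is non-positive on all $J$-invariant planes.*

**Theorem C.** *A compact Kähler surface whose Ricci tensor has constant eigenvalues is either Kähler–Einstein or locally a product of two Riemann surfaces of constant curvature.*

We do not prove the full conjecture. Higher dimensions are not treated, and four-manifolds with $\chi+3\tau<0$ are covered only under the curvature conditions supplied by Theorem B and Proposition 4.

### Method

The Ricci condition produces a divergence-free vector field that is quadratic in the Nijenhuis tensor and its derivative. We combine it with two other vector fields, using the singular weight $|\nabla\omega|^{-2t}$. For $3/4\le t<1$, the derivative terms in the divergence form a sum of squares. Letting $t\to1$ gives Theorem B. For a non-Kähler Einstein structure, Theorem B forces $W^-$ to be large, and the Gauss–Bonnet and signature formulas then give $\chi+3\tau<0$.

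## 2. Structure equations

In Sections 2–4, $(M,g,J)$ is a closed almost Kähler four-manifold with $J$-invariant Ricci tensor.

Put $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $R(X,Y,Z,W)=g(R(X,Y)Z,W)$. The curvature operator is defined by
$$\langle\mathcal R(X\wedge Y),Z\wedge W\rangle=-R(X,Y,Z,W).$$
Here the forms $e^{ij}=e^i\wedge e^j$, $i<j$, are orthonormal for an orthonormal coframe $(e^i)$. The diagonal blocks of $\mathcal R$ on $\Lambda^+\oplus\Lambda^-$ are $\mathcal R^\pm=W^\pm+s/12$. All tensors are extended complex-linearly.

Take a local orthonormal frame with $e_2=Je_1$ and $e_4=Je_3$. Set
$$\theta^1=e^1+ie^2,\qquad\theta^2=e^3+ie^4,\qquad\Omega=\theta^1\wedge\theta^2,$$
and let $Z_1,Z_2$ be the dual $(1,0)$-vectors. Indices $a,b,c,d$ run over $1,2$, repeated indices are summed, and $\varepsilon_{ab}$ is skew with $\varepsilon_{12}=1$. Then
$$\omega=\tfrac i2\,\theta^a\wedge\bar\theta^a,\qquad g(Z_a,\bar Z_b)=\tfrac12\delta_{ab},\qquad\Omega\wedge\bar\Omega=4\,dV.$$
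We write $R_{a\bar bc\bar d}=R(Z_a,\bar Z_b,Z_c,\bar Z_d)$, and similarly for other components.

The Levi-Civita connection has the form
$$\nabla Z_b=\varphi_{ab}\otimes Z_a-\varepsilon_{ab}\,n\otimes\bar Z_a,\tag{1}$$
where $\varphi$ is a skew-Hermitian matrix of $1$-forms and $n$ is a complex $1$-form. It follows that
$$\nabla\omega=i\,n\otimes\Omega-i\,\bar n\otimes\bar\Omega .$$
Thus $d\omega=0$ says that $n=n_a\theta^a$ has type $(1,0)$. Put
$$u=n_a\bar n_a=\tfrac1{16}|\nabla\omega|^2.$$

The matrix $\varphi$ defines the canonical Hermitian connection. Let $D$ be its exterior covariant derivative and $\Phi=d\varphi+\varphi\wedge\varphi$ its curvature. Since $\nabla$ is torsion-free,
$$D\theta^a=d\theta^a+\varphi_{ab}\wedge\theta^b=\varepsilon_{ab}\,\bar n\wedge\bar\theta^b=\bar n_a\bar\Omega.\tag{2}$$
The $n_a$ are the components of the global tensor $n\otimes\Omega$. Hence
$$Dn_a=dn_a-n_b\varphi_{ba}-n_a\operatorname{tr}\varphi,\qquad Dn=dn-\operatorname{tr}\varphi\wedge n.$$
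Appended subscripts denote covariant derivatives for this connection. For example,
$$Dn_a=n_{ab}\theta^b+n_{a\bar b}\bar\theta^b,\qquad Dn_{ab}=n_{abc}\theta^c+n_{ab\bar c}\bar\theta^c .$$

Differentiate (1), using $\varepsilon^2=-1$ and $\varepsilon\varphi+\varphi^T\varepsilon=(\operatorname{tr}\varphi)\varepsilon$. This gives
$$\Phi_{ab}=2R(\cdot,\cdot,Z_b,\bar Z_a)-\delta_{ab}\,n\wedge\bar n,\qquad Dn=2R(\cdot,\cdot,Z_1,Z_2).\tag{3}$$
On the other hand, (2) gives
$$Dn=(n_{21}-n_{12})\,\Omega-n_{a\bar b}\,\theta^a\wedge\bar\theta^b+u\,\bar\Omega .$$

The off-diagonal block of $\mathcal R$ is the trace-free Ricci tensor. The Ricci tensor is $J$-invariant exactly when this block annihilates $\Lambda^{2,0}\oplus\Lambda^{0,2}$. By (3), $Dn$ is therefore self-dual, so its $(1,1)$-part is a multiple of $\omega$. We conclude that
$$n_{a\bar b}=\psi\,\delta_{ab},\qquad 2R_{a\bar b12}=-\psi\,\delta_{ab},\qquad 2R_{\bar1\bar212}=u,\tag{4}$$
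where $\psi\Omega$ is a globally defined $(2,0)$-form. By (3), (4) and the pair symmetry of $R$,
$$\Phi_{ab}^{0,2}=\delta_{ab}\,\bar\psi\,\bar\Omega.\tag{5}$$

Now apply $D$ to $Dn_a=n_{ab}\theta^b+\psi\bar\theta^a$:
$$-n_d\Phi_{da}-n_a\operatorname{tr}\Phi=Dn_{ab}\wedge\theta^b+n_{ab}\bar n_b\,\bar\Omega+D\psi\wedge\bar\theta^a+\psi n_a\Omega .$$
By (5) and (3), the $(0,2)$- and $(1,1)$-parts of this equation are
$$\varepsilon_{ab}\psi_{\bar b}=n_{ab}\bar n_b+3\bar\psi n_a,\tag{6}$$
$$n_{ab\bar c}=\psi_b\delta_{ac}+2n_dR_{b\bar ca\bar d}+2n_aR_{b\bar cd\bar d}-3n_an_b\bar n_c.\tag{7}$$

## 3. Four divergence formulas

For a $(1,0)$-form $\alpha=\alpha_a\theta^a$, put $\operatorname{div}\alpha=\operatorname{Re}\alpha_{a\bar a}$. By (2),
$$d\big(\iota_{\alpha_a\bar Z_a}(\Omega\wedge\bar\Omega)\big)=d\big(\alpha_a\varepsilon_{ab}\,\Omega\wedge\bar\theta^b\big)=\alpha_{a\bar a}\,\Omega\wedge\bar\Omega,$$
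because the torsion terms vanish by type. So $\operatorname{div}\alpha$ is the Riemannian divergence of $\operatorname{Re}(\alpha_a\bar Z_a)$.

On $U=\{u>0\}$, put $[\alpha]=u^{-1}\operatorname{Re}(\alpha_a\overline{u_a})$. For a real function $f$ of one variable,
$$\operatorname{div}\big(f(u)\alpha\big)=f(u)\operatorname{div}\alpha+uf'(u)\,[\alpha].\tag{8}$$

We use $\partial u=u_a\theta^a$ and three further $(1,0)$-forms:
$$\beta_a=\bar\psi n_a,\qquad \zeta_a=n_{ab}\bar n_b+4\bar\psi n_a,\qquad \xi_a=u_a-\frac{u_c\bar n_c}{u}\,n_a .$$
The forms $\beta$ and $\zeta$ are smooth on $M$, and $\xi$ is smooth on $U$.

At a point of $U$, choose the frame so that $n_1=\sqrt u$ and $n_2=0$. Then $\mathcal N=\operatorname{span}(e_1,e_2)$ by (2). In such an *adapted* frame, write
$$A=n_{11},\quad B=n_{12},\quad C=n_{21},\quad E=n_{22},\quad P=\bar\psi .$$
For complex numbers, let $z\cdot w=\operatorname{Re}(z\bar w)$. A change of adapted frame multiplies $A$ and $P$ by a common phase, $B$ and $C$ by a common phase, and $E$ by a phase. So the real quadratic expressions below are well defined on $U$.

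Define bounded real functions on $U$ by
$$H=R_{1\bar11\bar1}=\tfrac14K(\mathcal N),\qquad H'=R_{2\bar22\bar2}=\tfrac14K(\mathcal N^\perp),\qquad G=R_{1\bar12\bar2}=\tfrac14\langle\mathcal Re^{12},e^{34}\rangle,$$
$$p=4H+4G-4u,\qquad q=4G+2H',\qquad m=4H+6G+2H'-3u .$$

**Lemma 1.** *On $U$ we have*
$$\operatorname{div}\zeta=0,\tag{9}$$
$$6\operatorname{div}\beta=4|P|^2-|A|^2-|E|^2-2B\cdot C-pu,\tag{10}$$
$$\operatorname{div}\xi=|B|^2+|E|^2-A\cdot P-B\cdot C+qu,\tag{11}$$
$$\operatorname{div}\partial u=|A|^2+|B|^2+|C|^2+|E|^2-2|P|^2+2\operatorname{div}\beta+mu,\tag{12}$$
*and*
$$\begin{aligned}[\zeta]&=|A|^2+5A\cdot P+4|P|^2+B\cdot C,&\qquad[\xi]&=|B|^2,\\ [\beta]&=A\cdot P+|P|^2,&[\partial u]&=|A+P|^2+|B|^2.\end{aligned}\tag{13}$$

*Proof.* We differentiate tensorial expressions first and then evaluate in an adapted frame.

By (4), $u_b=n_{ab}\bar n_a+\bar\psi n_b$. So the four forms have components
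$$\partial u=\sqrt u\,(A+P,\,B),\quad \beta=\sqrt u\,(P,\,0),\quad\zeta=\sqrt u\,(A+4P,\,C),\quad\xi=\sqrt u\,(0,\,B).$$
This gives (13).

*Proof of (9).* By (2), $D\Omega=\varepsilon_{ab}\bar n_a\,\theta^b\wedge\bar\Omega$. Hence
$$d(\psi\Omega)=\psi_{\bar b}\,\bar\theta^b\wedge\Omega+\psi\,D\Omega=\iota_Y(\Omega\wedge\bar\Omega),\qquad Y=\varepsilon_{ab}\psi_{\bar b}\,\bar Z_a+\psi\bar n_aZ_a .$$
Since $d^2=0$, the complex vector field $Y$ is divergence-free. By (6), $\operatorname{Re}Y=\operatorname{Re}(\zeta_a\bar Z_a)$, and (9) follows.

*Proof of (10).* Put $y=\operatorname{Re}(\psi_b\bar n_b)$. By (4),
$$\operatorname{div}\beta=y+2|P|^2.\tag{14}$$
The first Bianchi identity and (4) give $R_{1\bar22\bar1}=G-R_{12\bar1\bar2}=G-u/2$. So (7) yields
$$n_{ab\bar a}\bar n_b=2\psi_b\bar n_b+2u\,(R_{1\bar aa\bar1}+R_{1\bar1d\bar d})-3u^2=2\psi_b\bar n_b+pu .$$
Also $n_{ab}\overline{n_{ba}}=|A|^2+|E|^2+2B\cdot C$. Therefore
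$$0=\operatorname{div}\zeta=2y+pu+|A|^2+|E|^2+2B\cdot C+4\operatorname{div}\beta .$$
Eliminating $y$ by (14) gives (10).

*Proof of (12).* Differentiating $u_b$ gives
$$u_{b\bar c}=n_{ab\bar c}\bar n_a+n_{ab}\overline{n_{ac}}+\overline{\psi_c}\,n_b+|\psi|^2\delta_{bc}.$$
By (7),
$$u_{1\bar1}=|A|^2+|C|^2+|P|^2+2y+(4H+2G-3u)u,$$
$$u_{2\bar2}=|B|^2+|E|^2+|P|^2+qu .$$
Add these two equations and use (14).

*Proof of (11).* We have $\xi_{a\bar a}=u_{2\bar2}-u_cT_c$, where
$$T_c=\Big(\frac{\bar n_cn_a}{u}\Big)_{\bar a}=\frac{\overline{n_{ca}}\,n_a+2\psi\bar n_c}{u}-\frac{\bar n_cn_a\overline{u_a}}{u^2}.$$
In the adapted frame, $T_1=\bar P/\sqrt u$ and $T_2=\bar C/\sqrt u$. Thus
$$\operatorname{div}\xi=u_{2\bar2}-(A+P)\cdot P-B\cdot C,$$
which is (11). ∎

Identity (9) is closely related to the local obstruction found by Armstrong (see [AD, §4]) and to the pointwise Sekigawa formula [ADM, Proposition 1]. The new step is to combine it with (11) using singular weights.

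## 4. Proof of Theorem B

Fix $t\in(0,1)$. Let $\eta$ be a smooth non-decreasing function that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For integers $j\ge1$, put
$$f_j(x)=\eta(jx)\,x^{-t},\qquad k_j(x)=\int_0^x\frac{f_j(z)}z\,dz,\qquad h_j(x)=jx\,\eta'(jx)\,x^{-t}.$$
These functions vanish near $x=0$ and satisfy
$$xf_j'=-tf_j+h_j,\qquad xk_j'=f_j,\qquad 0\le h_j\le c_0\,x^{-t},\tag{15}$$
with $c_0$ independent of $j$. For each $x>0$, we have $f_j(x)\uparrow x^{-t}$ and $h_j(x)\to0$ as $j\to\infty$.

From now on, $f_j,k_j,h_j$ are evaluated at $u$. They are then smooth functions with compact support in $U$, so the divergence theorem applies without any assumption on the zero set of $u$.

The next lemma will allow us to remove the cutoff.

**Lemma 2.** *For every $t\in(0,1)$, the function $S=|A|^2+|B|^2+|C|^2+|E|^2+|P|^2$ satisfies $\int_Uu^{-t}S<\infty$.*

*Proof.* For a constant $L>0$, consider
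$$\alpha_j=f_j\,(L\xi+\partial u)+\big(L-\tfrac13\big)k_j\,\zeta .$$
By (8), (15) and Lemma 1,
$$\operatorname{div}\alpha_j=f_j\Big(LQ_1+Q_2+\big(Lq+m-\tfrac p3\big)u\Big)+h_j\big(L[\xi]+[\partial u]\big),\tag{16}$$
where
$$Q_1=|A+2P|^2+(1-t)|B|^2+|E|^2,$$
$$Q_2=\tfrac13|A|^2-\tfrac53A\cdot P-2|P|^2-t|A+P|^2+(1-t)|B|^2-B\cdot C+|C|^2+\tfrac23|E|^2 .$$

Regard $Q_1$ and $Q_2$ as quadratic forms on $\mathbb C^5$. The form $Q_1$ is non-negative, with null space $\{B=E=0,\ A=-2P\}$. On this null space,
$$Q_2=\big(\tfrac83-t\big)|P|^2+|C|^2,$$
which is positive definite. By compactness of the unit sphere, there are $L,c>0$, depending only on $t$, such that $LQ_1+Q_2\ge cS$.

The last term of (16) is non-negative by (13). Integrating (16) therefore gives
$$c\int_Uf_jS\le\int_Uu^{1-t}\,\big|Lq+m-\tfrac p3\big|<\infty .$$
Let $j\to\infty$ and apply monotone convergence. ∎

**Proposition 3.** *For every $t\in(0,1)$,*
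$$\int_Uu^{1-t}(p-q)=\int_Uu^{-t}\Big((1-t)|B|^2+2\Big|A+\frac{7-3t}2P\Big|^2+\frac{30t-9t^2-17}2\,|P|^2\Big).\tag{17}$$

*Proof.* Consider $\gamma_j=f_j\,(\xi+6\beta)+3k_j\,\zeta$. By (8), (15) and Lemma 1,
$$\operatorname{div}\gamma_j=f_j\big(Q+(q-p)u\big)+h_j\big([\xi]+6[\beta]\big),\tag{18}$$
where
$$\begin{aligned}Q={}&\big(|B|^2+|E|^2-A\cdot P-B\cdot C\big)+\big(4|P|^2-|A|^2-|E|^2-2B\cdot C\big)\\&-t\big(|B|^2+6A\cdot P+6|P|^2\big)+3\big(|A|^2+5A\cdot P+4|P|^2+B\cdot C\big)\\={}&(1-t)|B|^2+2|A|^2+(14-6t)\,A\cdot P+(16-6t)|P|^2 .\end{aligned}$$
Completing the square shows that $Q$ is the expression in parentheses on the right of (17).

Integrate (18) and let $j\to\infty$. Every term on the right is bounded by a constant times $u^{-t}S+u^{1-t}$, which is integrable by Lemma 2. Since $f_j\to u^{-t}$ and $h_j\to0$ pointwise on $U$, dominated convergence gives (17). ∎

**Proof of Theorem B.** The polynomial $30t-9t^2-17$ is increasing on $[\frac34,1]$ and equals $\frac7{16}$ at $t=\frac34$. So the right side of (17) is non-negative for $\frac34\le t<1$. Letting $t\to1$, bounded convergence gives
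$$\int_U(p-q)\ge0 .$$
Since
$$2(p-q)=8H-4H'-8u=2K(\mathcal N)-K(\mathcal N^\perp)-\tfrac12|\nabla\omega|^2,$$
this is the stated inequality.

If $g$ is Einstein, then $\mathcal R$ commutes with the Hodge star, so $K(\mathcal N)=K(\mathcal N^\perp)$. If also $K\le0$ on $J$-invariant planes, the inequality forces $\nabla\omega=0$. ∎

## 5. The Einstein case

Suppose now that $\operatorname{Ric}=\lambda g$ and that $(g,J)$ is **not** Kähler. Let $V$ be the volume of $M$.

An Einstein metric is real-analytic in harmonic coordinates [DK]. The harmonic form $\omega$ is then real-analytic, and so is $u$. Since $u\not\equiv0$, the set $M\setminus U$ has measure zero. We need not distinguish between integrals over $U$ and over $M$.

The operator $\mathcal R$ preserves $\Lambda^\pm$, and $\operatorname{tr}\mathcal R^\pm=\lambda$. In an adapted frame, let $\omega'=e^{12}-e^{34}\in\Lambda^-$, and put
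$$\kappa=\tfrac12\langle\mathcal R\omega,\omega\rangle,\qquad r=\tfrac12\langle\mathcal R\omega',\omega'\rangle .$$
Thus $\kappa$ and $r$ are diagonal entries of $\mathcal R^+$ and $\mathcal R^-$ in orthonormal bases.

Under the metric, $Z_1\wedge Z_2$ corresponds to $\bar\Omega/4$. Hence
$$R_{\bar1\bar212}=-\tfrac1{16}\langle\mathcal R\Omega,\bar\Omega\rangle=-\tfrac18(\lambda-\kappa).$$
Combining this with (4), and using $e^{12}=\frac12(\omega+\omega')$ and $e^{34}=\frac12(\omega-\omega')$, we obtain
$$\kappa=\lambda+4u,\qquad H=H'=\frac{\kappa+r}8,\qquad G=\frac{\kappa-r}8 .\tag{19}$$
In particular, $p=\lambda$ and $m=\frac32\lambda+3u$.

By (10) and (12),
$$\operatorname{div}(\partial u+4\beta)=|B-C|^2+2|P|^2+(m-p)u .$$
The form $\partial u+4\beta$ is smooth on $M$. Integrating, we recover Sekigawa's formula:
$$\int_M\Big(|B-C|^2+2|P|^2+\frac\lambda2u+3u^2\Big)=0 .\tag{20}$$

**Proposition 4.** *A closed, non-Kähler, almost Kähler Einstein four-manifold has $\lambda<0$ and*
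$$\int_M(r+\lambda)\ \ge\ 12\int_Mu\ >\ 0 .\tag{21}$$
*In particular, the mean value of the largest eigenvalue of $W^-$ is greater than $|s|/3$.*

*Proof.* Since $u\not\equiv0$, (20) gives $\lambda<0$. By (19), $K(\mathcal N)=\frac12(\lambda+4u+r)$. Theorem B says that $\int K(\mathcal N)\ge8\int u$, which is (21).

The largest eigenvalue of $W^-$ is at least $r-\lambda/3$. By (21), the mean of this function exceeds $-4\lambda/3=|s|/3$. ∎

**Proof of Theorem A.** We show that a non-Kähler structure must have $\chi+3\tau<0$.

*An upper bound for $2\chi+3\tau$.* The form $\rho=i\operatorname{tr}\Phi$ represents $2\pi c_1$. In an adapted frame, (3) gives $\rho=\mathcal R\omega-4u\,e^{12}$. The form $\mathcal R\omega$ is self-dual, so its $(1,1)$-part is $\kappa\omega$. By (5) and (19),
$$\rho=\lambda\,e^{12}+(\lambda+4u)\,e^{34}+2i\bar\psi\,\bar\Omega-2i\psi\,\Omega .$$
Since $c_1^2=2\chi+3\tau$, integrating $\rho\wedge\rho$ and using (20) gives
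$$\begin{aligned}4\pi^2(2\chi+3\tau)&=\int_M\big(2\lambda^2+8\lambda u+32|P|^2\big)\\&=2\lambda^2V-16\int_M\big(|B-C|^2+3u^2\big)\ <\ 2\lambda^2V.\end{aligned}\tag{22}$$
This is a form of LeBrun's inequality [L2].

*A lower bound for $2\chi-3\tau$.* For an Einstein metric, the Gauss–Bonnet and signature formulas [B, Chapter 6] give
$$4\pi^2(2\chi-3\tau)=\int_M\Big(2|W^-|^2+\frac{s^2}{24}\Big)=2\int_M|\mathcal R^-|^2,$$
where $|\cdot|$ is the Hilbert–Schmidt norm on $\operatorname{End}\Lambda^-$.

The symmetric $3\times3$ matrix $\mathcal R^-$ has trace $\lambda$ and a diagonal entry $r$. Therefore
$$|\mathcal R^-|^2\ \ge\ r^2+\tfrac12(\lambda-r)^2=3\lambda^2-4\lambda(r+\lambda)+\tfrac32(r+\lambda)^2 .$$
By Proposition 4, the term $-4\lambda(r+\lambda)$ has positive integral. Hence
$$4\pi^2(2\chi-3\tau)>6\lambda^2V.\tag{23}$$

Together, (22) and (23) give $2\chi-3\tau>3(2\chi+3\tau)$. That is, $\chi+3\tau<0$. ∎

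**Proof of Theorem C.** Let $(M,g,I)$ be a compact Kähler surface with constant Ricci eigenvalues. Suppose that it is neither Einstein nor locally a product of Riemann surfaces of constant curvature.

By [ADM, Theorem 2], both Ricci eigenvalues are negative. By [ADM, Corollary 1], $(M,I)$ then carries a Kähler–Einstein metric $\tilde g$ with Einstein constant $\lambda<0$, together with a non-integrable almost Kähler structure $(\tilde g,J)$. Here $\tilde g$ is obtained by rescaling $g$ on one Ricci eigenspace, and $J$ by reversing the sign of $I$ on one eigenspace. So $J$ and $I$ induce opposite orientations.

Orient $M$ by $J$. The Kähler form of $(\tilde g,I)$ is then a parallel section of $\Lambda^-$. The operator $\mathcal R^-$ of $\tilde g$ multiplies this form by $\lambda$ and annihilates its orthogonal complement. Thus $\mathcal R^-$ has eigenvalues $\lambda,0,0$, and $r\le0$ everywhere on $U$. Since $\lambda<0$, this contradicts (21). ∎
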